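\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{assu}{Assumption}
\newtheorem{exam}{Example}
\newtheorem{alg}{Procedure}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\ov}{\triangleright}
\newcommand{\htau}{\hat{\tau}}

\title{Minimax Rates for Global Treatment Effect Estimation\\ under Smooth Network Interference}
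\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The global treatment effect compares the average outcome when every unit in a network is treated with the average outcome when none is. Known guarantees for estimating it require a very sparse network, good clusters, or a parametric outcome model. In this paper, we assume only that each outcome depends smoothly, to order $s$, on the treatments, and study the minimax risk over all designs and estimators. For every network, we show that the minimax mean-squared error lies between constant multiples of $\kappa$ and $\kappa^{2s/(2s+1)}$, where $\kappa$ is an explicit quantity of order $d/n$ on $d$-regular graphs with $n$ units. Both ends are attained. It follows that the global effect can be estimated consistently if and only if the neighborhoods of two random units have vanishing Jaccard similarity. When the network is drawn from a graphon of any rank with edge density $\rho_n$, we find under mild conditions that the minimax rate is exactly $\rho_n^{2s/(2s+1)}$. It is attained by a simple ego-cluster design paired with a new extrapolation estimator, for which we also give confidence intervals. Contrasts between treatment probabilities in $(0,1)$ have the faster minimax rate $\rho_n$.
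\end{abstract}

\section{Introduction}

Many network experiments are run in order to decide whether a treatment should be given to everyone. The quantity that informs this decision is the global effect, i.e., the difference in average outcomes between treating all units and treating none. It is hard to estimate because a unit that is adjacent to two others cannot be treated for the sake of one and left untreated for the sake of the other.

The existing literature deals with this conflict in two ways. The first lets outcomes depend arbitrarily on the treatments of neighbors, and uses only units whose neighborhoods are entirely treated or entirely untreated \citep{ugander2023,kandiros2024}. On graphs with $n$ units and maximum degree $d$, this yields a mean-squared error of order $d^2/n$. The barrier near $d=\sqrt n$ is real: In an Erd\H{o}s--R\'enyi graph with $d\gg\sqrt{n\log n}$ any two units share a neighbor, so no assignment produces units of both kinds. The second approach assumes additional structure, such as good clusters or a spatial geometry \citep{leung2022,viviano2023}, or outcomes that are additive or low-degree polynomials in the treatments \citep{cortez2023,lu2024}.

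\citet{li2022} showed that much denser networks can be handled nonparametrically if outcomes are smooth in the fraction of treated neighbors. For graphs drawn from a low-rank graphon with edge density $\rho_n$, they estimate the effect of an infinitesimal change in the treatment probability with error $\sqrt{\rho_n}$. They also remark that evaluating a different treatment probability seems difficult unless the graph is very sparse. Is smoothness enough to estimate the global effect? If so, on which networks, with which design, and how accurately?

In this paper, we answer these questions. We characterize the networks on which the global effect can be estimated under smooth interference, bound the minimax risk from both sides on every network, and find its exact order under random graph asymptotics.

\subsection{Smooth Network Interference}

Units $i=1,\ldots,n$ have fixed potential outcomes $Y_i(w)$ for $w\in\{0,1\}^n$. The experimenter draws a single assignment $W$ and observes $Y_i=Y_i(W)$. Let $\bar V(\pi)=n^{-1}\sum_i\EE_\pi[Y_i(W)]$ be the mean outcome under independent Bernoulli$(\pi)$ treatments. Our main target is the global effect
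\[
\tau=\frac1n\sum_{i=1}^n\big(Y_i(\one)-Y_i(\zero)\big)=\bar V(1)-\bar V(0).
\]
The total effect studied by \citet{li2022} is the derivative $\bar V'(\pi)$. For a class $\cY$ of potential outcomes, the minimax risk is
\begin{equation}
\label{eq:risk}
\cR(\cY)=\inf_{\text{design},\,\htau}\ \sup_{Y(\cdot)\in\cY}\ \EE\big[(\htau-\tau)^2\big].
\end{equation}
A design is any joint law of $W$ and auxiliary random variables $\zeta$, and an estimator is any function of $(W,\zeta,Y_1,\ldots,Y_n)$. Both may depend on the network.

We describe the network by a known \emph{influence matrix} $P$, with nonnegative entries and row sums at most one. The main example comes from an undirected graph with adjacency matrix $E$, neighborhoods $\cN_i$ and degrees $N_i=|\cN_i|$:
\[
P^E_{ii}=\frac12,\qquad P^E_{ij}=\frac{E_{ij}}{2N_i}\ \text{ for } j\neq i,
\]
where $0/0=0$. Weighted and directed networks are allowed as well. Write $\Delta_jY(w)=Y(w_j=1;w_{-j})-Y(w_j=0;w_{-j})$, and let $\Delta_J$ be the composition of the $\Delta_j$ over $j\in J$. Fix an integer $s\geq1$ and a constant $B>0$.

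\begin{assu}[Smooth Interference]
\label{assu:smooth}
We have $n^{-1}\sum_iY_i(\zero)^2\leq B^2$ and, for all $i$ and $w$,
\begin{equation}
\label{eq:smooth}
|\Delta_JY_i(w)|\leq B\prod_{j\in J}P_{ij}\qquad\text{whenever } 1\leq|J|\leq s.
\end{equation}
We denote this class by $\cY_s(P)$.
\end{assu}

For $s=1$ and $P=P^E$, condition \eqref{eq:smooth} says that direct effects are bounded and that no single neighbor moves $Y_i$ by more than $B/(2N_i)$. Baselines may vary arbitrarily across the network, neighbors may matter in different ways, and interactions of every order may be present. For $s=3$, the following special case is the outcome model of \citet{li2022}, without their requirement that the $f_i$ be independently sampled.

\begin{assu}[Smooth Anonymous Interference]
\label{assu:anon}
We have $Y_i(w)=f_i(w_i,X_i(w))$, where $X_i(w)=\sum_jE_{ij}w_j/N_i$. The functions $f_i(0,\cdot)$ and $f_i(1,\cdot)$ have continuous derivatives of orders $0,\ldots,s$ on $[0,1]$, all bounded by $B$. We denote this class by $\cA_s(E)$.
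\end{assu}

\begin{prop}
\label{prop:nest}
Assumption \ref{assu:anon} implies Assumption \ref{assu:smooth} with $P=P^E$ and with $2^{s+1}B$ in place of $B$.
\end{prop}

Proofs that do not appear in the text are in Appendix \ref{sec:proofs}. We treat the network as fixed, except in Section \ref{sec:graphon}, where we use the following model.

\begin{assu}[Random Graph]
\label{assu:graphon}
The types $U_i$ are independent and uniform on $[0,1]$. Given the types, edges are independent with probabilities $\min\{1,\rho_nG(U_i,U_j)\}$. Here $G\geq0$ is symmetric and measurable with $0<\iint G<\infty$, and $\rho_n\leq1$ satisfies $n\rho_n/\log n\to\infty$. We write $g(u)=\int_0^1G(u,t)\,dt$.
\end{assu}

\subsection{Overview of Main Contributions}

First, in Section \ref{sec:est}, we propose an estimator for a simple design in which randomly drawn units take turns claiming their neighborhoods. Later arrivals find part of their neighborhood already assigned, and we remove the resulting bias by extrapolating to the first arrival. On any graph whose degrees are of order $d$, the mean-squared error is of order at most $(d/n)^{2s/(2s+1)}$. We also prove a central limit theorem with an estimable variance.

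Next, in Section \ref{sec:minimax}, we prove our main result. For an explicit quantity $\kappa(P)$, obtained by sorting the columns of $P$, every network satisfies
\begin{equation}
\label{eq:main}
c\,B^2\kappa(P)\ \leq\ \cR(\cY_s(P))\ \leq\ C_s\,B^2\kappa(P)^{2s/(2s+1)}.
\end{equation}
This gives a necessary and sufficient condition for consistent estimation. In particular, it suffices that the maximum degree be $o(n)$.

Finally, in Section \ref{sec:graphon}, we show that $\rho_n^{2s/(2s+1)}$ is the exact minimax rate on graphon networks, even under anonymous interference. In the setting of \citet{li2022}, the best possible error for the global effect is thus $\rho_n^{3/7}$. For contrasts $\bar V(\pi_1)-\bar V(\pi_0)$ with $0<\pi_0<\pi_1<1$ it is $\sqrt{\rho_n}$, the accuracy they obtained for an infinitesimal change.

The closest earlier results on \eqref{eq:risk} are due to \citet*{kandiros2026} and \citet{karwa2026}, who place no smoothness restriction across exposures. For the global effect, the former bound the risk between $\sqrt{\bar d_2}/n$ and $\lambda_2/n$, where $\bar d_2$ and $\lambda_2$ are the average degree and top eigenvalue of the two-hop graph. Their model is larger than ours, and their upper bound is the better one on very sparse graphs. \citet{faridani2026} find the minimax rate over designs and linear estimators when spillovers decay with distance. Lipschitz conditions on interference appear in \citet*{jagadeesan2020}, and \citet*{peng2025} use second-order differences to bound the bias of an estimator of $\tau$. To our knowledge, neither the rates above nor a characterization of consistency was previously available under smoothness alone.

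\subsection{Notation}

Constants $c,C>0$ may change from line to line. They depend only on $s$, except in statements about graphons, where they may also depend on $G$, $\pi_0$ and $\pi_1$. By rescaling, we take $B=1$ in all proofs after that of Proposition \ref{prop:nest}. We write $P_i(S)=\sum_{j\in S}P_{ij}$. Assumption \ref{assu:smooth} implies that
\begin{equation}
\label{eq:lip}
|Y_i(w)-Y_i(w')|\leq B\,P_i(\{j:w_j\neq w'_j\}),\qquad |Y_i(w)|\leq b_i:=|Y_i(\zero)|+B,
\end{equation}
where $n^{-1}\sum_ib_i^2\leq4B^2$. We identify $Y_i$ with its multilinear extension to $[0,1]^n$. Its mixed derivative in a set $J$ of distinct coordinates is an average of values of $\Delta_JY_i$, and so obeys \eqref{eq:smooth}. Derivatives with a repeated coordinate vanish.

A \emph{partial assignment} is a vector $\eta\in\{0,1,*\}^n$, where $*$ means unassigned. The \emph{overlay} $\eta\ov\eta'$ has $j$-th entry $\eta_j$ if $\eta_j\neq*$, and $\eta_j'$ otherwise. This operation is associative. We also use the Efron--Stein inequality \citep{steele1986}: If $T$ is a function of independent variables, and $T^{(u)}$ is obtained by independently resampling the $u$-th of them, then $\Var[T]\leq\frac12\sum_u\EE[(T-T^{(u)})^2]$.

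\section{Estimating the Global Effect}
\label{sec:est}

The design has to use the network. Under Bernoulli$(\pi)$ randomization on a graph with degrees much larger than $\log n$, Hoeffding's inequality shows that all the $X_i(W)$ are close to $\pi$ with high probability. The data then say nothing about the $f_i$ away from $\pi$.

A natural remedy is to sample a few units, called egos, and to assign each one's whole neighborhood to treatment or control. Such ego-cluster designs were proposed by \citet{saintjacques2019}, and are analyzed under a linear model by \citet*{liu2026}. In a dense network the neighborhoods of different egos overlap. We resolve overlaps by order of arrival, and then exploit the fact that this order is random. Let $S_i=\{j:P_{ij}>0\}$.

\begin{alg}[Arrival-order extrapolation]
\label{alg:arrival}
The input is an integer $k\geq s$.
\begin{enumerate}
\item For $t=1,\ldots,k$, independently draw a uniform ego $I_t\in\{1,\ldots,n\}$ and a fair coin $A_t\in\{0,1\}$. Let $\eta_t$ equal $A_t$ on $S_{I_t}$ and $*$ elsewhere.
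\item Run the experiment with $W=\eta_1\ov\cdots\ov\eta_k\ov\zero$, and set $Z_t=2(2A_t-1)Y_{I_t}$.
\item Regress $Z_t$ on $1,(t-1),\ldots,(t-1)^{s-1}$ by least squares. Report the intercept $\htau$.
\end{enumerate}
\end{alg}

The order of arrival is only part of the randomization, and outcomes are measured once. Further arrivals would not change $Z_1,\ldots,Z_k$. If we keep drawing egos on a graph until every unit is assigned, we obtain the 1-hop-max cluster design of \citet{ugander2023}. Our results therefore apply to that design too, and $k$ and $s$ are then needed only at the analysis stage. \citet*{cortez2022} also use polynomial extrapolation, but across repeated measurements in a staggered rollout.

\subsection{A Smoothness Lemma for Random Overlays}

The first ego controls its entire neighborhood, so $\EE[Z_1]=\tau$. The following lemma shows that $\EE[Z_t]$ is close to a polynomial in $t$. It places no restriction on how neighborhoods overlap.

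\begin{lemm}
\label{lemm:overlay}
Suppose that $Y_i$ satisfies \eqref{eq:smooth}. Let $\eta_1,\eta_2,\ldots$ be i.i.d.\ partial assignments with $\PP[\eta_{1j}\neq*]\leq q_j$. Fix $w\in\{0,1\}^n$ and let $F(t)=\EE[Y_i(\eta_1\ov\cdots\ov\eta_t\ov w)]$. Then, for every integer $t\geq0$,
\[
\bigg|\sum_{l=0}^s(-1)^l\binom slF(t+l)\bigg|\leq CB\sum_jP_{ij}\,q_j^s.
\]
\end{lemm}

\begin{proof}
For $z\in\{0,1\}^s$, let $v(z)$ be the overlay of $\eta_1,\ldots,\eta_t$, then of those $\eta_{t+l}$ with $z_l=1$ in increasing order, and finally of $w$. Writing $|z|=\sum_lz_l$, we have $\EE[Y_i(v(z))]=F(t+|z|)$. Extend $v$ multilinearly to a map from $[0,1]^s$ to $[0,1]^n$. Up to sign, the sum in the lemma is the expectation of
\begin{equation}
\label{eq:alt}
\sum_{z\in\{0,1\}^s}(-1)^{s-|z|}\,Y_i(v(z))=\int_{[0,1]^s}\partial_1\cdots\partial_s(Y_i\circ v)(z)\,dz.
\end{equation}
For $K\subseteq\{1,\ldots,s\}$, let $\partial_K$ be the mixed derivative in $(z_l)_{l\in K}$. By the chain rule,
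\[
\partial_1\cdots\partial_s(Y_i\circ v)=\sum_{\{K_1,\ldots,K_r\}}\ \sum_{j_1,\ldots,j_r}(\partial_{j_1}\cdots\partial_{j_r}Y_i)(v)\prod_{a=1}^r\partial_{K_a}v_{j_a},
\]
where the outer sum is over partitions of $\{1,\ldots,s\}$. If $\eta_{t+l,j}=*$, then $v_j$ does not depend on $z_l$. Thus $|\partial_Kv_j|\leq2^{|K|}\prod_{l\in K}1\{\eta_{t+l,j}\neq*\}$, and \eqref{eq:alt} is bounded in absolute value by
\[
2^s\sum_{\{K_1,\ldots,K_r\}}\ \prod_{a=1}^r\bigg(\sum_jP_{ij}\prod_{l\in K_a}1\{\eta_{t+l,j}\neq*\}\bigg).
\]
The $r$ factors are independent. The $a$-th has mean at most $\sum_jP_{ij}q_j^{|K_a|}\leq(\sum_jP_{ij}q_j^s)^{|K_a|/s}$, by H\"older's inequality and $\sum_jP_{ij}\leq1$. These exponents add up to one.
\end{proof}

\subsection{A Central Limit Theorem}

Let $q_j=n^{-1}\#\{i:j\in S_i\}$ be the probability that a random ego claims $j$. Let $\nu_j=n^{-1}\sum_iP_{ij}$ be the average influence of $j$, and write $\nu(S)=\sum_{j\in S}\nu_j$. The extent to which egos crowd each other is measured by
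\[
\chi=\max\bigg\{\Big(\sum_j\nu_jq_j^s\Big)^{1/s},\ \Big(\frac1n\sum_i\nu(S_i)^2\Big)^{1/2}\bigg\}\leq1.
\]
For a graph with all degrees in $[d/L,d]$, we have $\nu_j\leq L/n$, and so $\chi\leq L(d+1)/n$.

\begin{theo}
\label{theo:arrival}
Under Assumption \ref{assu:smooth}, Procedure \ref{alg:arrival} satisfies
\begin{equation}
\label{eq:mse}
\EE\big[(\htau-\tau)^2\big]\leq CB^2\big(k^{-1}+(k\chi)^{2s}\big).
\end{equation}
If $\chi>0$ and $k=s+\lfloor\chi^{-2s/(2s+1)}\rfloor$, this is at most $CB^2\chi^{2s/(2s+1)}$.

Furthermore, consider a sequence of problems with $s$ and $B$ fixed, in which $n^{-1}\sum_iY_i(\zero)^4$ is bounded and $\sigma^2=2n^{-1}\sum_i(Y_i(\one)^2+Y_i(\zero)^2)-\tau^2$ is bounded away from zero. Let $\hat\sigma^2$ be the sample variance of $Z_1,\ldots,Z_k$. If $k\to\infty$ and $k^{2s+1}\chi^{2s}\to0$, then
\[
\frac{\sqrt k\,(\htau-\tau)}{s\,\hat\sigma}\Rightarrow\mathcal N(0,1).
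\]
\end{theo}

Thus $\htau\pm1.96\,s\hat\sigma/\sqrt k$ is an asymptotically exact 95\% confidence interval. It is the usual interval for $k$ independent observations, widened by a factor of $s$ to pay for extrapolation.

\section{Minimax Risk on Arbitrary Networks}
\label{sec:minimax}

We now allow any influence matrix, including those with hubs or with many weak ties. Let $P_{(1)j}\geq\cdots\geq P_{(n)j}$ be the sorted entries of the $j$-th column of $P$, and define
\[
H(D)=\frac1n\sum_{j=1}^n\sum_{r>D}P_{(r)j},\qquad
\kappa(P)=\min_{D\in\{0,\ldots,n\}}\bigg\{\frac Dn+H(D)^2\bigg\}\leq1.
\]
Here $H(D)$ is the average influence that is lost if each unit may only affect the $D$ units on which it has the most influence.

\begin{theo}
\label{theo:main}
There are an absolute constant $c>0$ and constants $C_s$ such that \eqref{eq:main} holds for every $n$, every $s\geq1$ and every influence matrix $P$. The lower bound holds even if outcomes are known to be additive in the treatments.
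\end{theo}

We can read $1/\kappa(P)$ as the effective sample size of the network. Since the lower bound holds for additive outcomes, assuming additivity in place of smoothness improves the risk by a factor of order at most $\kappa^{-1/(2s+1)}$, and never makes the difference between consistency and inconsistency. For graphs, the resulting criterion has a simple form.

\begin{coro}
\label{coro:iff}
Fix $s\geq1$ and $B$, and let $E_n$ be any sequence of graphs on $n$ units. Then $\cR(\cY_s(P^{E_n}))\to0$ if and only if
\[
\Jac(E_n):=\frac1{n^2}\sum_{i\neq i'}\frac{|\cN_i\cap\cN_{i'}|}{|\cN_i\cup\cN_{i'}|}\to0.
\]
The same is true if we also require that $|Y_i(w)|\leq B$ for all $i$ and $w$.
\end{coro}

\begin{exam}[Degree Bounds]
If a graph has maximum degree $d$, then $H(d+1)=0$, and so $\kappa\leq(d+1)/n$. If it is $d$-regular, then $H(D)\geq1/4$ for $D<d/2$, and so $\kappa\geq d/(16n)$. A sequence of regular graphs therefore admits consistent estimation exactly when $d=o(n)$.
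\end{exam}

\begin{exam}[Disjoint Cliques]
\label{exam:cliques}
Suppose that the graph is a disjoint union of cliques of size $d+1$, and assign each clique by a fair coin. By \eqref{eq:lip} and Cauchy--Schwarz, the unbiased estimator $2n^{-1}\sum_i(2W_i-1)Y_i$ has variance at most $16B^2(d+1)/n$. The lower bound in \eqref{eq:main} is thus attained.
\end{exam}

\subsection{A Design for Arbitrary Networks}

Procedure \ref{alg:arrival} can be noisy on irregular networks, because an early ego with large $\nu(S_i)$ contaminates many later ones. We therefore use a fixed order in which such egos come last, much like the importance ordering of \citet{kandiros2024}. A fixed order leaves no variation in arrival time from which to extrapolate. We restore this variation by having each ego add simulated contamination to its own neighborhood. The idea of adding noise in order to extrapolate it away comes from simulation-extrapolation \citep{cook1994}, and the weights below are those of the iterated bootstrap \citep{hall1988}.

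Fix $D\in\{1,\ldots,n\}$. Mark the $D$ largest entries in each column of $P$, breaking ties arbitrarily, and let $T_i$ be the set of $j$ for which entry $(i,j)$ is marked. Then $r_i=P_i(T_i^c)$ has average $H(D)$. Let $o_{ix}=P_i(T_i\cap T_x)$. Since each $j$ lies in $D$ of the sets $T_x$, we have $\sum_xo_{ix}\leq D$ for all $i$. By averaging, every nonempty set $\cV$ of units contains an $x$ with $\sum_{i\in\cV}o_{ix}\leq D$. Removing such units one at a time, we may relabel the units so that
\begin{equation}
\label{eq:order}
\sum_{i>x}o_{ix}\leq D\qquad\text{for all }x.
\end{equation}

\begin{alg}[Simulated contamination]
\label{alg:general}
Set $p=(D/n)^{1/(2s+1)}/(2sD)$.
\begin{enumerate}
\item For $i=1,\ldots,n$, define a partial assignment $\xi_i$ as follows. Let $\Lambda_i$ be the law of $\xi_1\ov\cdots\ov\xi_{i-1}$, where the empty overlay is $(*,\ldots,*)$. Draw, independently of each other and of all earlier draws,
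\[
O_i\sim\text{Bernoulli}(p),\quad A_i\sim\text{Bernoulli}(1/2),\quad L_i\sim\text{Uniform}\{1,\ldots,s\},\quad\eta_{i,2},\ldots,\eta_{i,s}\sim\Lambda_i.
\]
If $O_i=0$, let $\xi_i=(*,\ldots,*)$. If $O_i=1$, let $\xi_i$ equal $\eta_{i,2}\ov\cdots\ov\eta_{i,L_i}\ov(A_i\one)$ on $T_i$ and $*$ elsewhere. When $L_i=1$, this overlay is just $A_i\one$.
\item Run the experiment with $W=\xi_1\ov\cdots\ov\xi_n\ov\zero$, and report
\[
\htau=\frac{2s}{np}\sum_{i=1}^nO_i\,(2A_i-1)\,(-1)^{L_i-1}\binom s{L_i}\,Y_i.
\]
\end{enumerate}
\end{alg}

Although the design is recursive, it can be sampled in expected polynomial time. We generate each $\eta_{i,l}$ only when $O_i=1$, and only on the coordinates that are needed. A recursive call involving coordinate $j$ then creates on average at most $spD\leq1/2$ further calls involving $j$, so the expected total number of calls is at most $2n$.

\subsection{Proof of Theorem \ref{theo:main}}
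\label{sec:mainproof}

\paragraph{Upper bound.}
Let $D$ attain the minimum defining $\kappa=\kappa(P)$. If $D=0$, then $|\tau|\leq H(0)=\sqrt\kappa$ by \eqref{eq:lip}, and $\htau=0$ suffices. Otherwise we use Procedure \ref{alg:general}.

We first truncate the outcomes. Let $Y_i^\circ(w)$ be the value of $Y_i$ after the coordinates of $w$ outside $T_i$ are set to zero, and define $\tau^\circ$ and $\htau^\circ$ using $Y^\circ$ in place of $Y$. The $Y_i^\circ$ satisfy Assumption \ref{assu:smooth} with influences $P_{ij}1\{j\in T_i\}$, and $|Y_i-Y_i^\circ|\leq r_i\leq1$. Hence
\begin{equation}
\label{eq:trunc}
|\tau-\tau^\circ|\leq H(D),\qquad
\EE\big[(\htau-\htau^\circ)^2\big]\leq C\,\EE\bigg[\Big(\frac1{np}\sum_iO_ir_i\Big)^2\bigg]\leq C\Big(H(D)^2+\frac1{np}\Big).
\end{equation}

For the bias, let $\eta_{i,1}=\xi_1\ov\cdots\ov\xi_{i-1}$ be the real contamination faced by unit $i$. Then $\eta_{i,1},\ldots,\eta_{i,s}$ are i.i.d.\ and independent of $(O_i,A_i,L_i)$, and each assigns any given coordinate with probability at most $pD$. When $O_i=1$, the assignment $W$ agrees on $T_i$ with $\eta_{i,1}\ov\cdots\ov\eta_{i,L_i}\ov(A_i\one)$. With $F_{ia}(l)=\EE[Y_i^\circ(\eta_{i,1}\ov\cdots\ov\eta_{i,l}\ov(a\one))]$, it follows that
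\[
\EE[\htau^\circ]=\frac1n\sum_i\sum_{a\in\{0,1\}}(2a-1)\sum_{l=1}^s(-1)^{l-1}\binom slF_{ia}(l).
\]
By Lemma \ref{lemm:overlay} with $t=0$, the innermost sum is within $C(pD)^s$ of $F_{ia}(0)=Y_i^\circ(a\one)$. Thus
\begin{equation}
\label{eq:bias}
|\EE[\htau^\circ]-\tau^\circ|\leq C(pD)^s.
\end{equation}

For the variance, note that $\htau^\circ$ is a function of the independent blocks $(O_x,A_x,L_x,\eta_{x,2},\ldots,\eta_{x,s})$, and resample the $x$-th block. Nothing changes unless the old or the new $O_x$ equals one. This event has probability at most $2p$, and is independent of the other blocks. When it occurs, $W$ changes only on $T_x$, and the terms of $\htau^\circ$ with $i<x$ do not change. By \eqref{eq:lip}, the change in $\htau^\circ$ is then at most $C(np)^{-1}(b_x+\sum_{i>x}O_io_{ix})$. Since $o_{ix}\leq1$, the ordering \eqref{eq:order} gives $\EE[(\sum_{i>x}O_io_{ix})^2]\leq pD+(pD)^2\leq1$. The Efron--Stein inequality yields
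\begin{equation}
\label{eq:var}
\Var[\htau^\circ]\leq\frac{Cp}{(np)^2}\sum_x(b_x^2+1)\leq\frac C{np}.
\end{equation}
Both $1/(np)$ and $(pD)^{2s}$ are constant multiples of $(D/n)^{2s/(2s+1)}$. Since $D/n\leq\kappa$ and $H(D)^2\leq\kappa\leq1$, the upper bound follows from \eqref{eq:trunc}--\eqref{eq:var}.

\paragraph{Lower bound.}
All our lower bounds use the following form of Le Cam's method \citep[see][Chapter 2]{tsybakov2009}. It applies to any real-valued estimand $\tau$.

\begin{lemm}
\label{lemm:lecam}
Fix a design and $\delta>0$. Let $\PP_+$ and $\PP_-$ be laws for the potential outcomes such that, under $\PP_\pm$, with probability at least $15/16$ the outcomes lie in $\cY$ and $\pm\tau\geq\delta$. Let $\TV(w)$ be the total variation distance between the two laws of $(Y_i(w))_{i\leq n}$. If $\EE[\TV(W)]\leq3/4$, then every estimator has worst-case mean-squared error at least $\delta^2/16$ over $\cY$.
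\end{lemm}

\begin{proof}
The two laws of the data are within $3/4$ in total variation, so $\PP_+[\htau\leq0]+\PP_-[\htau>0]\geq1/4$. Under one of them, with probability at least $1/8-1/16$, the outcomes lie in $\cY$ and $|\htau-\tau|\geq\delta$.
\end{proof}

The idea is to let baseline shocks travel along the same edges as treatments, so that no assignment can separate the two. We may assume that $\kappa>0$. Let $D$ now be the smallest nonnegative integer with $H(D)^2\leq D/n$. Then $1\leq D\leq n$, $\kappa\leq2D/n$ and $\kappa\leq2H(D-1)^2$. Hence
\[
\theta:=\min\big\{\sqrt{D/n},\,H(D-1)\big\}\geq\sqrt{\kappa/2}.
\]
The entries $\min\{P_{ij},P_{(D)j}\}$ add up to at least $nH(D-1)$. We can therefore choose $\lambda\leq1$ so that the entries $Q_{ij}=\lambda\min\{P_{ij},P_{(D)j}\}$ add up to $n\theta$. Write the $j$-th column sum of $Q$ as $n\theta\mu_j$, so that $\sum_j\mu_j=1$. The maximum of each column is attained at least $D$ times, and so
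\begin{equation}
\label{eq:flat}
\sum_iQ_{ij}^2\leq(n\theta\mu_j)^2/D.
\end{equation}
Let the $\varepsilon_j$ be independent standard Gaussians, and let $\PP_\pm$ be the law of
\begin{equation}
\label{eq:prior}
Y_i(w)=\sum_{j:\,\mu_j>0}Q_{ij}\bigg(\frac{\varepsilon_j}{4\sqrt{\mu_j}}\pm\frac{w_j}{16}\bigg).
\end{equation}
These outcomes are additive, satisfy \eqref{eq:smooth} for every $s$, and have $\tau=\pm\theta/16$. By \eqref{eq:flat}, $\EE[n^{-1}\sum_iY_i(\zero)^2]\leq n\theta^2/(16D)\leq1/16$. By Markov's inequality, they thus lie in $\cY_s(P)$ with probability at least $15/16$.

For any $w$, the outcome vector is a fixed linear function of the Gaussian variables in parentheses in \eqref{eq:prior}. The Kullback--Leibler divergence between the two laws of these variables is $\sum_jw_j\mu_j/8\leq1/8$, so $\TV(w)\leq1/4$ by Pinsker's inequality. Lemma \ref{lemm:lecam} now applies to every design, and gives $\cR(\cY_s(P))\geq2^{-12}\theta^2\geq2^{-13}\kappa$. \qed

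\section{Sharp Rates under Random Graph Asymptotics}
\label{sec:graphon}

We now turn to the setting of \citet{li2022}. The graph is drawn first, and all risks are conditional on it. Our lower bounds in this section hold under anonymous interference, while the matching upper bounds do not need it.

\subsection{The Global Effect}

One might hope that a better design could match the rate $\rho_n$ that Example \ref{exam:cliques} gives for cliques of the same density. The obstacle is that no assignment on a random graph can bring many units close to full treatment while bringing many others close to full control.

\begin{lemm}
\label{lemm:extreme}
Under Assumption \ref{assu:graphon}, there are a set $\mathcal U\subseteq[0,1]$ and constants $c_0\in(0,1/8]$ and $C_0>0$, depending only on $G$, with the following property. Let $k=k_n$ be integers with $C_0\log n/(n\rho_n^2)\leq k\leq2/\rho_n$, and set $h=c_0k\rho_n$. With probability tending to one, the set $\cV=\{i:U_i\in\mathcal U\}$ contains at least $c_0n$ units, none of them isolated, and every $w\in\{0,1\}^n$ satisfies
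\begin{equation}
\label{eq:extreme}
\min\big\{\#\{i\in\cV:X_i(w)<h\},\ \#\{i\in\cV:X_i(w)>1-h\}\big\}<k.
\end{equation}
\end{lemm}

In other words, for one of the two endpoints, at most of order $h/\rho_n$ units in $\cV$ have exposure within $h$ of it. This is the situation of a nonparametric regression with $1/\rho_n$ evenly spread design points, and it leads to the same rate.

\begin{theo}
\label{theo:graphon}
Under Assumption \ref{assu:graphon}, with probability tending to one,
\begin{equation}
\label{eq:graphonlower}
\cR(\cA_s(E))\geq cB^2\min\bigg\{\rho_n^{2s/(2s+1)},\ \frac{n\rho_n^2}{\log n}\bigg\}.
\end{equation}
Suppose furthermore that
\begin{equation}
\label{eq:regular}
\inf_u\int_0^1\min\{1,G(u,t)\}\,dt>0\qquad\text{and}\qquad\EE\big[g(U_1)^{\max\{4,\,s+1\}}\big]<\infty.
\end{equation}
Then $\chi=O_p(\rho_n)$, so Procedure \ref{alg:arrival} with $k=s+\lfloor\chi^{-2s/(2s+1)}\rfloor$ has worst-case mean-squared error $O_p(B^2\rho_n^{2s/(2s+1)})$ over both $\cA_s(E)$ and $\cY_s(P^E)$. If also $\rho_n\geq(\log n/n)^{(2s+1)/(2s+2)}$, then both minimax risks are of exact order $B^2\rho_n^{2s/(2s+1)}$ in probability.
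\end{theo}

All of these conditions follow from those under which \citet{li2022} estimate the indirect effect. For $s=3$ we need only $\rho_n\geq(\log n/n)^{7/8}$, and the rank of $G$ plays no role. If $G$ is bounded, then $\kappa(P^E)=O_p(\rho_n)$, so Theorem \ref{theo:graphon} shows that the upper bound in \eqref{eq:main} is attained. For bounded $G$ and smaller $\rho_n$, the bound of order $n\rho_n^2$ from \citet{kandiros2024} matches \eqref{eq:graphonlower} up to a factor of $\log n$.

\subsection{Contrasts between Treatment Probabilities}

Let $\cR_{\pi_0,\pi_1}$ denote the minimax risk \eqref{eq:risk} for the estimand $\bar V(\pi_1)-\bar V(\pi_0)$. The construction in Section \ref{sec:mainproof} has a bounded, anonymous version that applies to every graph.

\begin{prop}
\label{prop:anonlower}
For any graph with minimum degree $d\geq1$ and any $0\leq\pi_0<\pi_1\leq1$,
\[
\cR_{\pi_0,\pi_1}(\cA_s(E))\geq cB^2(\pi_1-\pi_0)^2\,d/n.
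\]
\end{prop}

Away from the endpoints, this bound is sharp on random graphs. The reason is that an ego aiming for treatment probability $\pi_1<1$ can offset contamination by treating its remaining neighbors with a higher probability, which is impossible when $\pi_1=1$.

\begin{theo}
\label{theo:interior}
Fix $0<\pi_0<\pi_1<1$ and $s\geq2$. Under Assumption \ref{assu:graphon}, suppose that $G$ is bounded and satisfies \eqref{eq:regular}, and that $\rho_n\geq(\log n/n)^{2/3}$. Then, with probability tending to one, both $\cR_{\pi_0,\pi_1}(\cA_s(E))$ and $\cR_{\pi_0,\pi_1}(\cY_s(P^E))$ lie in $[cB^2\rho_n,\,CB^2\rho_n]$.
\end{theo}

\section{Discussion}

We have shown that smoothness alone makes the global effect estimable from a single experiment, on every network in which typical neighborhoods are nearly disjoint. A regular network of degree $d$ is worth at most about $n/d$ independent clusters, and for very smooth outcomes it is worth nearly that many even if it has no clusters at all.

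Several questions remain open. Cliques and random graphs show that $\kappa(P)$ alone cannot locate the risk within \eqref{eq:main}, and it would be interesting to find a measure of expansion that does. A logarithmic gap remains for very sparse random graphs. We have also taken $s$ and $P$ as known. Finally, our results concern rates. Our estimators use only the outcomes of the egos, and their constants grow with $s$, so covariate adjustment and the outcomes of other units may matter a great deal in practice.

\begin{thebibliography}{99}

\bibitem[Cook and Stefanski(1994)]{cook1994}
J.~R. Cook and L.~A. Stefanski. Simulation-extrapolation estimation in parametric measurement error models. \emph{Journal of the American Statistical Association}, 89, 1994.

\bibitem[Cortez et~al.(2022)Cortez, Eichhorn, and Yu]{cortez2022}
M.~Cortez, M.~Eichhorn, and C.~L. Yu. Staggered rollout designs enable causal inference under interference without network knowledge. \emph{Advances in Neural Information Processing Systems}, 35, 2022.

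\bibitem[Cortez-Rodriguez et~al.(2023)]{cortez2023}
M.~Cortez-Rodriguez, M.~Eichhorn, and C.~L. Yu. Exploiting neighborhood interference with low-order interactions under unit randomized design. \emph{Journal of Causal Inference}, 11, 2023.

\bibitem[Faridani and Niehaus(2026)]{faridani2026}
S.~Faridani and P.~Niehaus. Linear estimation of global average treatment effects. arXiv:2209.14181, version of 2026.

\bibitem[Hall and Martin(1988)]{hall1988}
P.~Hall and M.~A. Martin. On bootstrap resampling and iteration. \emph{Biometrika}, 75, 1988.

\bibitem[Jagadeesan et~al.(2020)Jagadeesan, Pillai, and Volfovsky]{jagadeesan2020}
R.~Jagadeesan, N.~S. Pillai, and A.~Volfovsky. Designs for estimating the treatment effect in networks with interference. \emph{Annals of Statistics}, 48, 2020.

\bibitem[Kandiros et~al.(2024)]{kandiros2024}
V.~Kandiros, C.~Pipis, C.~Daskalakis, and C.~Harshaw. The conflict graph design: Estimating causal effects under arbitrary neighborhood interference. arXiv:2411.10908, 2024.

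\bibitem[Kandiros et~al.(2026)Kandiros, Harshaw, and S\"avje]{kandiros2026}
V.~Kandiros, C.~Harshaw, and F.~S\"avje. A design-based minimax theory for network experiments. arXiv:2608.04909, 2026.

\bibitem[Karwa and Airoldi(2026)]{karwa2026}
V.~Karwa and E.~M. Airoldi. Minimax designs and estimators for causal inference under network interference. arXiv:2611.08560, 2026.

\bibitem[Leung(2022)]{leung2022}
M.~P. Leung. Rate-optimal cluster-randomized designs for spatial interference. \emph{Annals of Statistics}, 50, 2022.

\bibitem[Li and Wager(2022)]{li2022}
S.~Li and S.~Wager. Random graph asymptotics for treatment effect estimation under network interference. \emph{Annals of Statistics}, 50, 2022. arXiv:2007.13302.

\bibitem[Liu et~al.(2026)Liu, Hu, and Zhang]{liu2026}
X.~Liu, F.~Hu, and J.~Zhang. Estimating treatment and spillover effects with the ego-cluster experimental design. arXiv:2605.00534, 2026.

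\bibitem[Lu et~al.(2024)]{lu2024}
X.~Lu, H.~Li, and H.~Liu. Estimation and inference of average treatment effects under heterogeneous additive treatment effect model. arXiv:2408.17205, 2024.

\bibitem[Peng et~al.(2025)Peng, Ye, and Zheng]{peng2025}
T.~Peng, N.~Ye, and A.~Zheng. Differences-in-neighbors for network interference in experiments. arXiv:2503.02271, 2025.

\bibitem[Saint-Jacques et~al.(2019)]{saintjacques2019}
G.~Saint-Jacques, M.~Varshney, J.~Simpson, and Y.~Xu. Using ego-clusters to measure network effects at LinkedIn. arXiv:1903.08755, 2019.

\bibitem[Steele(1986)]{steele1986}
J.~M. Steele. An Efron--Stein inequality for nonsymmetric statistics. \emph{Annals of Statistics}, 14, 1986.

\bibitem[Tsybakov(2009)]{tsybakov2009}
A.~B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\bibitem[Ugander and Yin(2023)]{ugander2023}
J.~Ugander and H.~Yin. Randomized graph cluster randomization. \emph{Journal of Causal Inference}, 11, 2023.

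\bibitem[Viviano et~al.(2023)]{viviano2023}
D.~Viviano, L.~Lei, G.~Imbens, B.~Karrer, O.~Schrijvers, and L.~Shi. Causal clustering: Design of cluster experiments under network interference. arXiv:2310.14983, 2023.

\end{thebibliography}

\appendix

\section{Proofs}
\label{sec:proofs}

\subsection{A variance lemma}

\begin{lemm}
\label{lemm:var}
Suppose that Assumption \ref{assu:smooth} holds with $B=1$. For $t=1,\ldots,k$, let $(I_t,A_t,\xi_t)$ be independent triples with $I_t$ uniform, $A_t\in\{0,1\}$ and $\xi_t\in\{0,1\}^n$. Let $\eta_t$ equal $\xi_t$ on $S_{I_t}$ and $*$ elsewhere, and set
\[
W=\eta_1\ov\cdots\ov\eta_k\ov\zero,\qquad e_t=2(2A_t-1)\big(Y_{I_t}(W)-Y_{I_t}(\xi_t)\big).
\]
Then $\EE[e_t^2]\leq4k\chi$, and $\Var[\sum_t\gamma_te_t]\leq C(\chi+k\chi^2)$ for any fixed weights with $|\gamma_t|\leq1/k$.
\end{lemm}

\begin{proof}
For $u<t$, let $m_{tu}=P_{I_t}(S_{I_u})\in[0,1]$. Given $I_u$, the variables $(m_{tu})_{t>u}$ are independent with mean $\nu(S_{I_u})$, and $\EE[\nu(S_{I_u})^2]\leq\chi^2$. Hence
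\[
\EE[m_{tu}]\leq\chi,\qquad\EE\bigg[\Big(\sum_{t>u}m_{tu}\Big)^2\bigg]\leq k\chi+k^2\chi^2.
\]
By \eqref{eq:lip}, $|e_t|\leq2\min\{1,\sum_{u<t}m_{tu}\}$, which gives the first claim.

Now resample the $u$-th triple, and use primes for the new values. For $t<u$ we have $e_t'=e_t$. For $t=u$ we have $\EE[(e_u-e_u')^2]\leq16k\chi$. For $t>u$ we have $|e_t-e_t'|\leq2(m_{tu}+m'_{tu})$, because $W$ changes only on $S_{I_u}\cup S_{I_u'}$. The change in $\sum_t\gamma_te_t$ thus has second moment at most $Ck^{-2}(k\chi+k^2\chi^2)$. Summing over $u$ in the Efron--Stein inequality gives the second claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nest}}

The difference $\Delta_JY_i$ vanishes unless $J\subseteq\cN_i\cup\{i\}$. Suppose that $J$ is such a set and contains $r$ neighbors of $i$. An $r$-th difference of $f_i(a,\cdot)$ with step $1/N_i$ is at most $BN_i^{-r}$ in absolute value (at most $B$ if $r=0$). Differencing in $w_i$ at most doubles this bound. Thus $|\Delta_JY_i|\leq2^{|J|+1}B\prod_{j\in J}P^E_{ij}$. Finally, $|Y_i(\zero)|\leq B$. \qed

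\subsection{Proof of Theorem \ref{theo:arrival}}

Let $x_t=(1,u_t,\ldots,u_t^{s-1})^\top$ with $u_t=(t-1)/k$, and let $\Gamma_k=k^{-1}\sum_tx_tx_t^\top$. Then $\htau=\sum_t\gamma_tZ_t$, where $\gamma_t$ is the first entry of $k^{-1}\Gamma_k^{-1}x_t$. The matrices $\Gamma_k$ are invertible for $k\geq s$. They converge to the $s\times s$ Hilbert matrix, whose inverse has top left entry $s^2$. Therefore
\begin{equation}
\label{eq:weights}
|\gamma_t|\leq C/k,\qquad k\sum_t\gamma_t^2=(\Gamma_k^{-1})_{11}\to s^2,\qquad\sum_t\gamma_t\,\ell(t-1)=\ell(0)
\end{equation}
for every polynomial $\ell$ of degree less than $s$. Since $\EE[Z_t^2]\leq16$ and $|\tau|\leq1$, the risk is always at most $C$. We may thus assume that $k\chi\leq1$.

Let $m(t)=\EE[Z_{t+1}]$, so that $m(0)=\tau$. Given $I_{t+1}=i$ and $A_{t+1}=a$, the outcome of this ego is $Y_i(\eta_1\ov\cdots\ov\eta_t\ov(a\one))$. Averaging Lemma \ref{lemm:overlay} over $i$ and $a$, we find that the $s$-th forward differences of $m$ are at most $C\sum_j\nu_jq_j^s\leq C\chi^s$ in absolute value. By Newton's forward difference formula, there is then a polynomial $\ell$ of degree less than $s$ with $\ell(0)=\tau$ and $|m(t)-\ell(t)|\leq C\binom ts\chi^s$. It follows from \eqref{eq:weights} that $|\EE[\htau]-\tau|\leq C(k\chi)^s$.

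The variables $Z_t^0=2(2A_t-1)Y_{I_t}(A_t\one)$ are i.i.d.\ with mean $\tau$ and variance $\sigma^2\leq16$. With $e_t=Z_t-Z_t^0$,
\begin{equation}
\label{eq:decomp}
\htau-\tau=\sum_t\gamma_t(Z_t^0-\tau)+\sum_t\gamma_te_t.
\end{equation}
The first sum has mean zero and variance at most $C/k$. By the bias bound and Lemma \ref{lemm:var} with $\xi_t=A_t\one$, the second has second moment at most $C(\chi+(k\chi)^{2s})$. Since $\chi\leq1/k$, this proves \eqref{eq:mse}.

Under the conditions of the central limit theorem, $(k\chi)^{2s}=o(1/k)$, and in particular $k\chi\to0$. The second sum in \eqref{eq:decomp} is therefore $o_p(k^{-1/2})$. The $Z_t^0$ have bounded fourth moments, so Lyapunov's theorem and \eqref{eq:weights} show that the first sum, multiplied by $\sqrt k/(s\sigma)$, is asymptotically standard Gaussian. Finally, the sample variance of the $Z_t^0$ is $\sigma^2+o_p(1)$ by Chebyshev's inequality, and $k^{-1}\sum_te_t^2=o_p(1)$ by Lemma \ref{lemm:var}. Hence $\hat\sigma/\sigma\to1$ in probability. \qed

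\subsection{Proof of Corollary \ref{coro:iff}}

For any influence matrix, define the mean overlap
\[
\bar o=\frac1{n^2}\sum_{i,i',j}\min\{P_{ij},P_{i'j}\}=\frac1{n^2}\sum_j\sum_r(2r-1)P_{(r)j}\leq1.
\]
Splitting the last sum at $r=D$ gives $(2D+1)H(D)/n\leq\bar o\leq2D/n+2H(D)$. The right inequality implies that $\bar o\leq4\sqrt\kappa$. The left one, with $D=\lfloor n\bar o^{2/3}\rfloor$, implies that $\kappa\leq2\bar o^{2/3}$. For $P=P^E$ and $i\neq i'$,
\[
\sum_j\min\{P_{ij},P_{i'j}\}=\frac{|\cN_i\cap\cN_{i'}|}{2\max\{N_i,N_{i'}\}}+\frac{E_{ii'}}{2N_i}+\frac{E_{ii'}}{2N_{i'}}.
\]
The last two terms add up to at most $n$ over all pairs, as do the terms with $i=i'$. Moreover, $|\cN_i\cup\cN_{i'}|$ lies between $\max\{N_i,N_{i'}\}$ and twice this value. Thus $\Jac(E)/2\leq\bar o\leq\Jac(E)+2/n$. It follows that $\kappa\to0$ if and only if $\Jac(E_n)\to0$, and Theorem \ref{theo:main} gives the first claim.

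For uniformly bounded outcomes, only necessity needs proof. Let $\Phi$ be the standard Gaussian distribution function, and choose $\beta>0$ so that $\beta\Phi$ and its first $s$ derivatives are bounded by one. Replace $Y_i(w)$ in \eqref{eq:prior} by $\beta\Phi(Y_i(w))$. The new outcomes are bounded by one and satisfy \eqref{eq:smooth}, and $\TV(w)$ does not increase.

With probability at least $15/16$, the original baselines satisfy $n^{-1}\sum_iY_i(\zero)^2\leq1$, and then at most a fraction $\theta/2$ of them exceed $\sqrt{2/\theta}$ in absolute value. The row sums of $Q$ are at most one and average to $\theta$. On this event, the new global effect therefore satisfies $\pm\tau\geq\beta\theta\,\Phi'(1+\sqrt{2/\theta})/32$. By Lemma \ref{lemm:lecam}, the risk stays away from zero along any subsequence on which $\kappa$ does. \qed

\subsection{Proof of Lemma \ref{lemm:extreme}}

Let $\bar G_u=\min\{1,G(u,\cdot)\}\in L^2[0,1]$. The set of $u$ with $\bar G_u\neq0$ and $g(u)<\infty$ has positive measure. Since $L^2$ is separable, this set is covered by countably many sets of the form
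\[
\mathcal U=\big\{u:\|\bar G_u-\phi\|_2\leq\|\phi\|_2/3,\ g(u)\leq K\big\},\qquad\phi\neq0,\quad K\in\{1,2,\ldots\}.
\]
Fix one that has positive measure. For all $u,u'\in\mathcal U$, we have $\langle\bar G_u,\bar G_{u'}\rangle\geq c_1:=2\|\phi\|_2^2/9$, and in particular $\int\bar G_u\geq c_1$. Because $n\rho_n/\log n\to\infty$, Chernoff's bound shows that, with probability tending to one, $|\cV|\geq n\,\PP[U_1\in\mathcal U]/2$ and $1\leq N_i\leq2Kn\rho_n$ for all $i\in\cV$.

Fix disjoint sets $\cV_0,\cV_1$ of $k$ units each. Condition on their types, and suppose that these all lie in $\mathcal U$. Given $U_j=t$, another unit $j$ has a neighbor in $\cV_a$ with probability at least
\[
1-\exp\Big(-\rho_n\sum_{i\in\cV_a}\bar G_{U_i}(t)\Big)\geq\frac{\rho_n}3\sum_{i\in\cV_a}\bar G_{U_i}(t),
\]
where we used $k\rho_n\leq2$. These events are conditionally independent for $a=0,1$. Integrating over $t$, we see that $j$ has neighbors in both sets with probability at least $c_1k^2\rho_n^2/9$, independently across $j$.

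For large $n$ there are at least $n/2$ such units $j$. By Chernoff's bound, at least $c_1nk^2\rho_n^2/36$ of them have neighbors in both sets, except with probability $\exp(-c_1nk^2\rho_n^2/144)$. With $C_0=432/c_1$, this probability is at most $n^{-3k}$. There are at most $n^{2k}$ pairs of sets. Hence, with probability at least $1-1/n$, the bound holds for all disjoint $\cV_0,\cV_1\subseteq\cV$ of size $k$.

On these events, suppose that \eqref{eq:extreme} fails for some $w$. As $h\leq1/4$, there are then disjoint $\cV_0,\cV_1\subseteq\cV$ of size $k$ with $X_i(w)<h$ on $\cV_0$ and $X_i(w)>1-h$ on $\cV_1$. A unit with neighbors in both sets is either a treated neighbor of a unit in $\cV_0$, or an untreated neighbor of a unit in $\cV_1$. Thus
\[
\frac{c_1nk^2\rho_n^2}{36}\leq\sum_{i\in\cV_0}N_iX_i(w)+\sum_{i\in\cV_1}N_i(1-X_i(w))<2kh\cdot2Kn\rho_n=4Kc_0\,nk^2\rho_n^2.
\]
This is a contradiction for $c_0=\min\{1/8,\ \PP[U_1\in\mathcal U]/2,\ c_1/(144K)\}$. \qed

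\subsection{Proof of Theorem \ref{theo:graphon}}

\paragraph{Lower bound.}
Let $k=\lceil\max\{\rho_n^{-2s/(2s+1)},\,C_0\log n/(n\rho_n^2)\}\rceil$. For large $n$ we have $k\leq2/\rho_n$. Fix a graph for which the conclusion of Lemma \ref{lemm:extreme} holds, and fix a design. By \eqref{eq:extreme}, there is an $a\in\{0,1\}$ such that the event
\begin{equation}
\label{eq:few}
\#\{i\in\cV:|X_i(W)-a|<h\}<k
\end{equation}
has probability at least $1/2$ under this design.

Let $\psi:\mathbb R\to[0,1]$ be a fixed smooth function with $\psi(0)=1$ that vanishes outside $(-1,1)$. Let the $\varepsilon_i$ be independent with density $\varphi(y)=12(1/2-|y|)_+^2$. Under $\PP_\pm$, set
\[
f_i(0,x)=f_i(1,x)=\varepsilon_i\pm(2a-1)\,\theta\,1\{i\in\cV\}\,\psi\Big(\frac{x-a}h\Big),\qquad\theta=\frac{c_2}{\sqrt k}.
\]
Since $k^{2s+1}\rho_n^{2s}\geq1$, we have $h^s\geq c_0^s/\sqrt k$. These outcomes therefore lie in $\cA_s(E)$ for a small enough constant $c_2\leq1/14$. They have $\pm\tau=\theta|\cV|/n\geq c_0\theta$.

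On the event \eqref{eq:few}, the two laws of the outcomes are product measures that differ in fewer than $k$ coordinates, each by a shift of at most $2\theta$. As $\int((\sqrt\varphi)')^2=12$, each such coordinate contributes at most $48\theta^2$ to the squared $L^2$ distance between the root densities. This squared distance is subadditive over products and bounds the squared total variation distance. Thus $\TV(W)\leq\sqrt{48k}\,\theta\leq1/2$ on \eqref{eq:few}, and so $\EE[\TV(W)]\leq3/4$. By Lemma \ref{lemm:lecam} the risk is at least $c/k$, which proves \eqref{eq:graphonlower}.

\paragraph{Upper bound.}
Write $d_j=N_j+1=|S_j|$ and $N_{\min}=\min_iN_i$. By \eqref{eq:regular} and Chernoff's bound, $N_{\min}\geq cn\rho_n$ with probability tending to one. Given $U_j$, the degree $N_j$ is binomial with mean at most $n\rho_ng(U_j)$. Hence $\sum_jd_j^r=O_p(n(n\rho_n)^r)$ for $r\leq\max\{4,s+1\}$.

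We have $q_j=d_j/n$ and $\nu_j\leq d_j/(nN_{\min})$. Moreover, by Cauchy--Schwarz, Young's inequality and the symmetry of the relation $j\in S_i$,
\[
\sum_i\Big(\sum_{j\in S_i}d_j\Big)^2\leq\sum_i\sum_{j\in S_i}d_id_j^2\leq\sum_i\sum_{j\in S_i}\frac{d_i^3+2d_j^3}3=\sum_id_i^4.
\]
It follows that
\[
\sum_j\nu_jq_j^s\leq\frac{\sum_jd_j^{s+1}}{n^{s+1}N_{\min}}=O_p(\rho_n^s),\qquad
\frac1n\sum_i\nu(S_i)^2\leq\frac{\sum_id_i^4}{n^3N_{\min}^2}=O_p(\rho_n^2).
\]
Thus $\chi=O_p(\rho_n)$, and we can apply Theorem \ref{theo:arrival} and Proposition \ref{prop:nest}. The last claim holds because the stated condition on $\rho_n$ makes the first term in \eqref{eq:graphonlower} the smaller one. \qed

\subsection{Proof of Proposition \ref{prop:anonlower}}

Take $\beta$ and $\Phi$ as in the proof of Corollary \ref{coro:iff}. Let the $\varepsilon_j$ be independent standard Gaussians, and set $a_i=\sqrt d\sum_jE_{ij}\varepsilon_j/N_i$ and $\theta=\sqrt{d/n}/4$. Under $\PP_\pm$, let $f_i(0,x)=f_i(1,x)=\beta\Phi(a_i\pm\theta x)$. These outcomes lie in $\cA_s(E)$, and
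\[
Y_i(w)=\beta\Phi\bigg(\frac1{N_i}\sum_jE_{ij}\big(\sqrt d\,\varepsilon_j\pm\theta w_j\big)\bigg).
\]
The Kullback--Leibler divergence between the laws of $\sqrt d\,\varepsilon\pm\theta w$ is at most $2\theta^2n/d=1/8$, so $\TV(w)\leq1/4$ for all $w$.

Since $\EE[a_i^2]\leq1$, we have $n^{-1}\sum_ia_i^2\leq16$ with probability at least $15/16$. On this event, at least half of the units have $|a_i|\leq6$, and hence $\pm f_i'\geq\beta\theta\Phi'(7)$ on $[0,1]$. All other units have $\pm f_i'\geq0$. Coupling the Bernoulli$(\pi_0)$ and Bernoulli$(\pi_1)$ assignments monotonically, we get
\[
\pm\big(\bar V(\pi_1)-\bar V(\pi_0)\big)\geq\beta\theta\,\Phi'(7)\,(\pi_1-\pi_0)/2.
\]
The claim follows from Lemma \ref{lemm:lecam}. \qed

\subsection{Proof of Theorem \ref{theo:interior}}

By Chernoff's bound, with probability tending to one, all degrees lie in $[cn\rho_n,Cn\rho_n]$ and any two distinct units have at most $C(n\rho_n^2+\log n)$ common neighbors. Fix such a graph. Then every $q_j$ is of order $\rho_n$, and $\chi\leq C\rho_n$. The lower bounds follow from Propositions \ref{prop:nest} and \ref{prop:anonlower}. By Proposition \ref{prop:nest}, it remains to prove the upper bound for $\cY_2(P^E)$.

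Let $\bar\pi=(\pi_0+\pi_1)/2$, $\delta=(\pi_1-\pi_0)/2$ and $c_*=1-\delta/\min\{\bar\pi,1-\bar\pi\}>0$. Take $k=\lceil c_*/\max_jq_j\rceil$, which is of order $1/\rho_n$. Draw $I_t$ and $A_t$ as in Procedure \ref{alg:arrival}. Given these, draw independent variables
\[
\xi_{tj}\sim\text{Bernoulli}\big(\bar\pi+(2A_t-1)\,\delta\,(1-q_j)^{-(t-1)}\big).
\]
The probabilities lie in $[0,1]$ because $(1-q_j)^{t-1}\geq1-c_*$ for $t\leq k$. Define $\eta_t$ and $W$ as in Lemma \ref{lemm:var}, and let $\htau=2k^{-1}\sum_t(2A_t-1)Y_{I_t}$. The variables $2(2A_t-1)Y_{I_t}(\xi_t)$ are independent with second moments at most $16$, so Lemma \ref{lemm:var} gives $\Var[\htau]\leq C(k^{-1}+\chi+k\chi^2)\leq C\rho_n$.

For the bias, condition on $I_t=i$ and $A_t=a$. The outcome of this ego is $Y_i(\eta_1\ov\cdots\ov\eta_{t-1}\ov\xi_t)$. For $u<t$, let $\tilde\eta_u$ be a fresh partial assignment with independent coordinates and the same marginals as $\eta_u$. These marginals are $\PP[\eta_{uj}\neq*]=q_j$ and $\PP[\eta_{uj}=1]=q_j\bar\pi$. Hence $\tilde\eta_1\ov\cdots\ov\tilde\eta_{t-1}\ov\xi_t$ has independent coordinates with means
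\[
\big(1-(1-q_j)^{t-1}\big)\bar\pi+(1-q_j)^{t-1}\bar\pi+(2a-1)\delta=\pi_a.
\]

We now replace $\eta_u$ by $\tilde\eta_u$, one $u$ at a time. Hold all other terms of the overlay fixed, and write $v(\eta)$ for the result when the $u$-th term is $\eta$. Its $j$-th coordinate depends only on $\eta_j$. With $v^*=v(*,\ldots,*)$, Taylor's theorem and \eqref{eq:smooth} give
\[
\bigg|Y_i(v(\eta))-Y_i(v^*)-\sum_j\partial_jY_i(v^*)\big(v_j(\eta)-v_j^*\big)\bigg|\leq\frac12\sum_{j\neq j'}P_{ij}P_{ij'}\,1\{\eta_j\neq*,\ \eta_{j'}\neq*\}.
\]
The linear term has the same mean under $\eta_u$ and $\tilde\eta_u$. The probability that distinct units $j$ and $j'$ are both assigned is at most $(|\cN_j\cap\cN_{j'}|+2)/n$ under $\eta_u$, and equals $q_jq_{j'}$ under $\tilde\eta_u$. Each replacement thus changes the expected outcome by at most $C(\rho_n^2+\log n/n)$. Summing over $u$, and averaging over $t$, $i$ and $a$, we obtain
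\[
\big|\EE[\htau]-\bar V(\pi_1)+\bar V(\pi_0)\big|\leq C\Big(\rho_n+\frac{\log n}{n\rho_n}\Big)\leq C\sqrt{\rho_n},
\]
where the last step uses $\rho_n\geq(\log n/n)^{2/3}$. \qed

\end{document}
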